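# Superdiffusivity of a charged polymer in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight the simple random walk on $\mathbb Z^d$ by $\exp\{-\beta H_n\}$, where

$$H_n=\sum_{1\le j<k\le n}\omega_j\omega_k V(S_j-S_k),$$

the charges are positive, and $V(x)$ is of order $(1+|x|)^{-\lambda}$. We prove that, at every temperature, the radius of gyration exceeds $n^\nu$ for some $\nu>1/2$ if $d=3$ and $1<\lambda<7/2$, or if $d=2$ and $1<\lambda<3$. Both ranges contain summable potentials for which the polymer is predicted to lie in the universality class of the self-avoiding walk. For $2\le\lambda\le d$ and $\lambda<4$, our lower bound has the predicted exponent $2/\lambda$. The proof rests on a self-improving estimate for the partition function.

## 1. Introduction

Kantor and Kardar [12] model a charged polymer by a simple random walk $\{S_k\}$ on $\mathbb Z^d$ whose $k$th vertex carries a random charge $\omega_k$. Chen [6] found the limit laws of the on-site energy $\sum_{j<k}\omega_j\omega_k1_{\{S_j=S_k\}}$, for symmetric charges, by comparing it with the self-intersection local time

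$$Q_n=\sum_{1\le j<k\le n}1_{\{S_j=S_k\}}.$$

The physical question behind the model is how the energy changes the shape of the chain. A chain with a net charge is expected to swell like the self-avoiding walk [2, 5], whose size should be $n^{\nu_d}$ with $\nu_2=3/4$ and $\nu_3\approx0.5876$ [7, 16]. On $\mathbb Z^2$ and $\mathbb Z^3$, however, it is not known that such a chain is larger than a free walk. This is open even for equal charges, where the energy is $Q_n$ and the model is the weakly self-avoiding walk.

We prove superdiffusivity when the repulsion has a power-law tail. The tail may be arbitrarily weak, and it may decay fast enough that it is predicted to have no effect on the exponent.

Throughout, $d\ge2$ and $|\cdot|$ is the maximum norm. The charges $\{\omega_k\}$ are i.i.d., independent of the walk, and take values in a compact subset of $(0,\infty)$. Constant charges are allowed. The potential $V:\mathbb Z^d\to(0,\infty)$ is invariant under permutations and sign changes of the coordinates, and is non-increasing in each $|x_i|$. We assume that

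$$C^{-1}(1+|x|)^{-\lambda}\le V(x)\le C(1+|x|)^{-\lambda},\qquad 1<\lambda<\min\Big\{4,\,2+\frac d2\Big\}.\tag{1.1}$$

For $\beta>0$, define

$$H_n=\sum_{1\le j<k\le n}\omega_j\omega_kV(S_j-S_k),\qquad Z_n=\mathbb E e^{-\beta H_n},\qquad d\mathbf P_n=Z_n^{-1}e^{-\beta H_n}\,d\mathbb P,\tag{1.2}$$

where $\mathbb P$ is the joint law of the walk and the charges. The main example is $\omega_k\equiv1$ and $V(x)=1_{\{x=0\}}+\varepsilon(1+|x|)^{-\lambda}$ with any $\varepsilon>0$. This is the weakly self-avoiding walk with a small tail added.

The radius of gyration $G_n$ is defined by

$$G_n^2=\frac1{n^2}\sum_{1\le j<k\le n}|S_j-S_k|^2.$$

Put $s=\min\{d,\lambda\}$, and let $\nu_*$ be the smaller root of $sx^2-(\lambda+2)x+2$. Our main result concerns the size of the polymer.

**Theorem 1.1.** *Assume (1.1) and let $\beta>0$. For every $\nu<\nu_*$ there is $c>0$ such that, for all large $n$,*

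$$\mathbf P_n\{G_n\le n^\nu\}\le\exp\{-n^c\}.\tag{1.3}$$

*In all cases $\nu_*>1/2$. If $\lambda\le d$, then*

$$\nu_*=\min\{1,2/\lambda\}.\tag{1.4}$$

*If $d=2$ and $2<\lambda<3$, or if $d=3$ and $3<\lambda<7/2$, then*

$$\nu_*=\frac4{\lambda+2+\sqrt{(\lambda+2)^2-8d}}.\tag{1.5}$$

We compare this with the predictions, none of which is used in the proofs. Pfeuty, Velasco and de Gennes [18] obtained the exponent $2/(d-2)$ for the Coulomb potential when $4<d<6$. Bouchaud, Mézard, Parisi and Yedidia [3] obtained $2/\lambda$ for $2\le\lambda\le4$ and $\lambda<d$. Thus (1.4) is the predicted value, in the physical dimension as well. For $\lambda\le2$ it is sharp, because $G_n\le n$.

Between the two halves of a chain of size $n^\nu$, the long-distance energy is of order $n^{2-\lambda\nu}$. By the usual power counting, the tail is therefore irrelevant for the self-avoiding walk when $\lambda>2/\nu_d$. This threshold is $8/3$ for $d=2$ and about $3.404$ for $d=3$. Theorem 1.1 covers

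$$d=2,\quad \frac83<\lambda<3\qquad\text{and}\qquad d=3,\quad \frac2{\nu_3}<\lambda<\frac72.\tag{1.6}$$

To our knowledge, it is the first proof of superdiffusivity for a model predicted to belong to the universality class of the three-dimensional self-avoiding walk.

Our second theorem is about the partition function. Since $V\ge0$, we have $Z_{m+n}\le Z_mZ_n$. Since $\lambda>1$, a straight path gives $Z_n\ge e^{-Cn}$. Hence $\mu=\lim_n Z_n^{1/n}$ exists, is positive, and satisfies $Z_n\ge\mu^n$. Write $\kappa_*=2-\lambda\nu_*$.

**Theorem 1.2.** *For every $\kappa>\kappa_*$ and all large $n$,*

$$\mu^n\le Z_n\le\mu^n\exp\{n^\kappa\}.\tag{1.7}$$

*Here $\kappa_*=0$ if $2\le\lambda\le d$, and $\kappa_*<1/4$ if $d=3$ and $3<\lambda<7/2$.*

It yields a bound on the local times $l(n,x)=\sum_{k=1}^n1_{\{S_k=x\}}$ at all scales, from which Theorem 1.1 follows.

**Theorem 1.3.** *Let $\kappa_*<\kappa\le1$. There is $A>0$ such that for every $n\ge2$, with $\mathbf P_n$-probability at least $1-\exp\{-n^\kappa\}$,*

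$$\sum_{|x-y|\le r}l(n,x)\le An^{\kappa/2}r^{\lambda/2}\qquad\text{for all }y\in\mathbb Z^d,\ r\ge1.\tag{1.8}$$

We do not obtain a matching upper bound on $G_n$ for $\lambda>2$, or a bound on the end-to-end distance. The proof needs a tail that is present and a finite value of $V(0)$. It therefore does not settle the problem for the weakly or strictly self-avoiding walk itself.

We turn to earlier rigorous work. The self-avoiding walk is diffusive for $d\ge5$ [4, 11], and it is sub-ballistic for $d\ge2$ [8]; see [1] for a quantitative version. On $\mathbb Z^3$, the known lower bounds on its size are far below $\sqrt n$. For the radius of gyration one has the volume bound $n^{1/3}$, and for the mean-square end-to-end distance the bound $n^{4/9}$ of Madras [15]. A recent preprint [17] obtains the exponent $3/4$ on the honeycomb lattice.

For long-range repulsion, Li and Mueller [14] show that three-dimensional Brownian motion with the Coulomb potential ($\lambda=1$) has linear size up to logarithms. Ballistic or superdiffusive behavior is proved in [20, 21] for interactions that grow with the spatial distance and decay along the chain.

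Theorem 1.2 should be compared with the bounds for the self-avoiding walk. There the correction to exponential growth is at most $\exp\{C\sqrt n\}$ by Hammersley and Welsh [10], and at most $\exp\{Cn^{2/5}\log n\}$ for $d=3$ by Kesten [13]. A bound with exponent $\kappa$ gives superdiffusivity in our model when $\kappa<2-\lambda/2$. Even Kesten's exponent would thus reach only $\lambda<16/5$, short of (1.6).

Our proof uses several classical ideas:

- Unfolding by reflections is due to Hammersley and Welsh [10].
- Using a stretched piece of the walk as a link, and averaging over translations to limit its intersections, goes back to Kesten [13]; see also [16, Chapter 3].
- Pairing a path with a mirror image is a standard device for building polygons [16, Chapter 3].
- The stretched paths of Lemma 3.3 are a rigorous form of the blob picture of Pincus [19] and de Gennes [9].

The new ingredient is a feedback between (1.7) and (1.8). A bound on $Z_n$ limits the density of the chain. This in turn produces stretched paths at every scale, and a hierarchy of such paths glues chains together so cheaply that the bound on $Z_n$ improves.

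The number $7/2$ can be seen as follows. Let $d=3$ and consider a chain of size $\sqrt n$. If $n^{1/4}$ reflections unfold it, it can be joined to other chains at a cost of about $n^{1/4}$. If they do not, it contains a strand that covers the distance $\sqrt n$ with only $n^{3/4}$ monomers. A randomly placed strand of this kind crosses a chain of density $n^{-1/2}$, again at a cost of $n^{1/4}$. On the other hand, staying within distance $\sqrt n$ costs $n^{2-\lambda/2}$ in tail energy, which is larger precisely when $\lambda<7/2$.

Section 2 derives density bounds from bounds on $Z_n$. Section 3 constructs stretched paths, and Section 4 assembles them into random connectors. Section 5 contains the gluing argument and the proofs of the three theorems. No outside result is needed.

## 2. Cutting estimates and local times

A *path* of length $m\ge0$ is a nearest-neighbor sequence $\gamma=(\gamma_0,\dots,\gamma_m)$ with $\gamma_0=0$. Its *monomers* are $\gamma_1,\dots,\gamma_m$, counted with multiplicity, and its *displacement* is $\gamma_m$. The *height* of a point is its first coordinate. We give $\gamma$ the weight

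$$w(\gamma)=(2d\mu)^{-m}\,\mathbb E\exp\Big\{-\beta\sum_{1\le j<k\le m}\omega_j\omega_kV(\gamma_j-\gamma_k)\Big\}.$$

The weight of a set of paths is the sum of the weights of its members. Weights are invariant under permutations and sign changes of the coordinates. The paths of length $m$ have total weight $z_m=\mu^{-m}Z_m$, and

$$z_m\ge1,\qquad\lim_{m\to\infty}\frac1m\log z_m=0.\tag{2.1}$$

Under $\mathbf P_n$, a path $\gamma$ of length $n$ has probability $w(\gamma)/z_n\le w(\gamma)$.

Suppose $\gamma$ is the concatenation of pieces $\gamma^1,\dots,\gamma^q$, each translated to start where the previous one ends. The *interaction* of two pieces is the sum of $V(x-y)$ over the monomers $x$ of one and $y$ of the other. Let $I$ be the sum of the interactions over all pairs of distinct pieces. The charges are independent and bounded above and below, so there are $c_1,c_2>0$ with

$$e^{-c_2I}\prod_{i=1}^qw(\gamma^i)\le w(\gamma)\le e^{-c_1I}\prod_{i=1}^qw(\gamma^i).\tag{2.2}$$

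We call $\kappa\in(0,1]$ *admissible* if there is $B>0$ such that

$$z_m\le\exp\{Bm^\kappa\},\qquad m=0,1,2,\dots.\tag{2.3}$$

The value $\kappa=1$ is admissible because $Z_m\le1$. To each $\kappa$ we associate

$$\nu=\frac{2-\kappa}\lambda.\tag{2.4}$$

**Lemma 2.1.** *Let $\kappa$ be admissible.*

(a) *There is $A>0$ such that, for every $n\ge2$, the paths of length at most $n$ that have more than $An^{\kappa/2}r^{\lambda/2}$ monomers in some cube $\{x:|x-y|\le r\}$, $r\ge1$, have total weight at most $\exp\{-n^\kappa\}$.*

(b) *For every $B'>0$ there is $\varepsilon>0$ such that, for every $m\ge1$, the paths of length $m$ and diameter at most $\varepsilon m^\nu$ have total weight at most $\exp\{-B'm^\kappa\}$.*

**Proof.** Suppose that $N\ge2$ monomers lie in a cube of radius $r\ge1$. Cut the path so that at least $\lfloor N/2\rfloor$ of them fall in each piece. By (1.1), the two pieces have interaction at least $cN^2r^{-\lambda}$.

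In (a), take $A\ge2$. Every path in question then has a cut with interaction at least $cA^2n^\kappa$. We sum over the length and the cutting time and apply (2.2) and (2.3). The total weight is at most

$$n^2\exp\{(2B-c_1cA^2)n^\kappa\},$$

which proves (a) for large $A$.

In (b), take $\varepsilon<1$. The set is empty unless $\varepsilon m^\nu\ge1$, and in that case $m\ge2$. Cutting at $\lfloor m/2\rfloor$ gives an interaction of at least $cm^2(\varepsilon m^\nu)^{-\lambda}=c\varepsilon^{-\lambda}m^\kappa$. The weight is thus at most $\exp\{(2B-c_1c\varepsilon^{-\lambda})m^\kappa\}$, and we take $\varepsilon$ small. □

A path of length at most $n$ is called *regular* if it is not one of the exceptional paths in (a). A regular path has at most

$$D(r)=\min\{n,\,An^{\kappa/2}r^{\lambda/2}\}\tag{2.5}$$

monomers in every cube of radius $r\ge1$.

## 3. Unfolding and stretched paths

Let $\gamma$ be a path of length $m$ with heights $h_0,\dots,h_m$. For $\sigma\in\{-1,1\}^m$, obtain $\gamma^\sigma$ by multiplying the first coordinate of the $i$th step by $\sigma_i$. Define

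$$U_p(\gamma)=\max\Big\{\sum_{i=1}^m\sigma_i(h_i-h_{i-1});\ \sigma\text{ changes sign at most }p\text{ times}\Big\}.$$

Fix a maximizer $\sigma$ and write $\gamma^{(p)}=\gamma^\sigma$. This path ends at height $U_p(\gamma)\ge0$.

**Lemma 3.1.** *Let $g_0,\dots,g_m$ be the heights of $\gamma^{(p)}$.*

(a) $w(\gamma^{(p)})\ge w(\gamma)$.

(b) *For all $j<k$, we have $g_j-g_k\le\frac12\{U_{p+2}(\gamma)-U_p(\gamma)\}$.*

(c) *If $0\le a_1\le b_1\le\dots\le a_q\le b_q\le m$, then $U_{2q}(\gamma)\ge\sum_{i=1}^q|h_{b_i}-h_{a_i}|$.*

**Proof.** Fix $j<k$. If $\sigma$ is constant on $(j,k]$, then $|g_k-g_j|=|h_k-h_j|$. Otherwise it takes both values there, and replacing it on $(j,k]$ by either constant does not increase the number of sign changes. Maximality then gives $g_k-g_j\ge\pm(h_k-h_j)$. In both cases $|g_k-g_j|\ge|h_k-h_j|$. The other coordinates are unchanged, so (a) follows from the monotonicity of $V$.

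Reversing $\sigma$ on $(j,k]$ adds at most two sign changes and raises the final height by $2(g_j-g_k)$. This proves (b).

For (c), the given times divide $[0,m]$ into at most $2q+1$ intervals. On each interval, choose the constant sign that makes its contribution non-negative. □

Since $(\gamma^\sigma)^\sigma=\gamma$, the map $\gamma\mapsto\gamma^{(p)}$ has at most as many preimages as there are available sign sequences. Let $\mathcal G$ be a set of paths of a common length at most $n$, where $n\ge2$. Let $F\ge1$, and choose $p(\gamma)\le2F$ for each $\gamma\in\mathcal G$. By (a),

$$w\big(\{\gamma^{(p(\gamma))};\ \gamma\in\mathcal G\}\big)\ge n^{-CF}w(\mathcal G).\tag{3.1}$$

The next lemma collects the inequalities between exponents that we shall need.

**Lemma 3.2.** *We have $\nu_*>1/2$ and $0\le\kappa_*<1$. If $\kappa_*<\kappa\le1$, then $1/4<\nu<1$ and*

$$1+\nu-s\nu<\kappa,\qquad\nu(2-s\nu)<\kappa,\qquad2-s\nu<2\kappa.\tag{3.2}$$

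**Proof.** The condition on $\kappa$ is equivalent to $1/\lambda\le\nu<\nu_*$.

If $\lambda\le d$, the roots of $sx^2-(\lambda+2)x+2$ are $1$ and $2/\lambda$. Moreover $2-s\nu=\kappa$, so (3.2) reduces to $\nu<1$ and $\kappa>0$.

If $\lambda>d$, then $s=d\ge2$. The polynomial equals $(d+4-2\lambda)/4>0$ at $1/2$ and is negative at $2/\lambda$. Hence $1/2<\nu_*<2/\lambda<1$, which also gives $0<\kappa_*<1$. The middle inequality in (3.2) says that the polynomial is positive at $\nu$, which is true for $\nu<\nu_*$.

The other two inequalities read $\nu(1+\lambda-d)<1$ and $\nu(2\lambda-d)<2$. It is enough to check their non-strict forms at $\nu_*$. As $\kappa_*=\nu_*(2-d\nu_*)$, we have

$$\kappa_*-(1+\nu_*-d\nu_*)=(1-\nu_*)(d\nu_*-1)\ge0,$$

$$2\kappa_*-(2-d\nu_*)=(2\nu_*-1)(2-d\nu_*)\ge0.\qquad\square$$

Until the end of the proof of Proposition 5.1, we fix an admissible $\kappa\in(\kappa_*,1]$. By Lemma 3.2 we can choose $\eta>0$ so small that

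$$\begin{aligned}&\max\Big\{\frac\kappa2,\ 1+\nu-s\nu,\ \kappa-\frac\kappa\nu+2-s\nu,\ 2-\kappa-s\nu\Big\}+15\eta<\kappa,\\&\max\Big\{\nu,\ 1+\kappa-\frac\kappa\nu,\ 1-\kappa\Big\}+8\eta<1-\frac\eta\kappa.\end{aligned}\tag{3.3}$$

In particular $\eta<\kappa$. We take $n$ large and set

$$F=\lceil n^{\kappa-\eta}\rceil,\qquad K=\lceil n^\eta\rceil,\qquad R=\lceil n^{\nu+\eta}\rceil.\tag{3.4}$$

The number $F$ is our budget of reflections, and we aim to prove that $z_n\le n^{CF}$. Constants may depend on the model and on $\kappa$, $\eta$ and $B$. They do not depend on $n$ or on the integer $T$ below.

We sort the paths of length $n$ into the classes

$$\mathcal G_T=\{\gamma;\ U_{2F}(\gamma)=T\},\qquad T=0,1,\dots,n.$$

Classes of weight less than one will be harmless. We therefore fix $T$ with

$$w(\mathcal G_T)\ge1,\qquad\text{and put}\qquad\rho=\max\{R,\lceil T/F\rceil\}\le n.\tag{3.5}$$

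For a sufficiently large constant $C_0$, define

$$m(r)=\begin{cases}C_0\,r\,\big(\max\{1,r/F\}\big)^{1/\nu-1},&1\le r\le R,\\[2pt] C_0\,n/F,&R<r\le\rho.\end{cases}\tag{3.6}$$

We record two consequences of (3.3). For large $n$ and all $1\le r\le\rho$,

$$m(r)\le n,\qquad m(r)^\kappa\le F,\tag{3.7}$$

$$K^s(\log n)\,m(r)D(r)r^{-s}\le F.\tag{3.8}$$

To check them, note that $1/\nu<4$ gives

$$m(R)\le Cn^{7\eta}\max\{n^\nu,\,n^{1+\kappa-\kappa/\nu}\},\qquad n/F\le n^{1-\kappa+\eta}.$$

The second line of (3.3) now yields $m(r)\le n^{1-\eta/\kappa}$, and hence (3.7).

For $r\le R$, the logarithm of $m(r)n^{\kappa/2}r^{\lambda/2-s}$ is a convex function of $\log r$. It is therefore largest at $r=1$ or at $r=R$. Since $n^{\kappa/2}R^{\lambda/2}\le Cn^{1+2\eta}$, we get

$$m(r)D(r)r^{-s}\le Cn^{9\eta}\max\{n^{\kappa/2},\ n^{1+\nu-s\nu},\ n^{\kappa-\kappa/\nu+2-s\nu}\}.$$

For $r>R$, the bound $D(r)\le n$ gives $m(r)D(r)r^{-s}\le Cn^{2-\kappa-s\nu+\eta}$. Finally $K^s\log n\le n^{5\eta}$, because $s<4$. Thus (3.8) follows from the first line of (3.3).

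**Lemma 3.3.** *For every integer $1\le r\le\rho$, the paths of length at most $m(r)$ that end at height at least $2r$ have total weight at least $n^{-CF}$.*

**Proof.** *Case $r\le R$.* Take $\varepsilon$ from Lemma 2.1(b) with $B'=2B+4$, and put

$$q=\min\{r,F\},\qquad\ell=\Big\lceil\Big(\frac{4dr}{\varepsilon q}\Big)^{1/\nu}\Big\rceil.$$

If $C_0$ is large, then $q\ell\le m(r)$. Cut a path of length $q\ell$ into $q$ pieces of length $\ell$, and call a piece small if its diameter is at most $\varepsilon\ell^\nu$. By (2.2), the paths with at least $q/2$ small pieces have weight at most

$$2^q\exp\{Bq\ell^\kappa-(B+2)q\ell^\kappa\}\le\frac12.$$

By (2.1), the remaining paths have weight at least $1/2$. Each of them has a coordinate that oscillates by more than $\varepsilon\ell^\nu$ on at least $q/(2d)$ of the pieces. By symmetry, the first coordinate has this property on a set of weight at least $1/(2d)$. On that set, Lemma 3.1(c) gives

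$$U_{2F}\ge\frac{q\,\varepsilon\ell^\nu}{2d}\ge2r.$$

We conclude by (3.1).

*Case $R<r\le\rho$.* Here $\rho=\lceil T/F\rceil\ge2$, so $T\ge F\rho/2$. By (3.1) and (3.5), the paths of length $n$ that end at height $T$ have weight at least $n^{-CF}$.

Put $q=\lfloor F/4\rfloor$. Cut such a path at its first visits to the heights $2\rho,4\rho,\dots,2q\rho$. This produces $q+1$ pieces. Each of the first $q$ rises by $2\rho$, and at least $\lceil q/2\rceil$ of these have length at most $2n/q$.

Let $E$ be the weight of all paths of length at most $2n/q$ that end at height $2\rho$. We designate $\lceil q/2\rceil$ of the short pieces and bound the contribution of each by $E$. For the other pieces we sum over their lengths, using (2.3) and the concavity of $x^\kappa$. By (2.2),

$$n^{-CF}\le2^q(n+1)^{q+1}\exp\{B(q+1)^{1-\kappa}n^\kappa\}\,E^{\lceil q/2\rceil}.$$

It follows that $\log E\ge-C\{\log n+(n/F)^\kappa\}$. By (3.7), this is at least $-CF\log n$. Since $2n/q\le m(r)$ for large $C_0$, the proof is complete. □

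## 4. Random connectors

We first prescribe the displacement of the stretched paths.

**Lemma 4.1.** *Let $1\le r\le\rho$, $r\le t<2r$ and $1\le i\le d$ be integers. There are two sets $\mathcal A^+(r,t,i)$ and $\mathcal A^-(r,t,i)$ of regular paths, each of weight at least $n^{-CF}$, with the following properties.*

(a) *All their members have length at most $m(r)$ and stay in $[-t,t]^d$.*

(b) *The displacements of a member of $\mathcal A^+(r,t,i)$ and a member of $\mathcal A^-(r,t,i)$ always add up to $2te_i$, where $e_i$ is the $i$th unit vector.*

**Proof.** Cut each path of Lemma 3.3 at the first time its norm equals $t$. By (2.3) and (3.7), all possible second pieces together have weight at most $(n+1)e^{BF}$. By (2.2), the first pieces then have weight at least $n^{-CF}$.

There are at most $(4n)^d$ possible endpoints. After increasing $C$, we may keep only the first pieces with one given endpoint $y$. As $|y|=t$, a symmetry of the lattice allows us to assume that $y_i=t$.

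Now discard the irregular paths. Their weight is at most $\exp\{-n^\kappa\}$, which is negligible because $F\log n=o(n^\kappa)$. The remaining paths form $\mathcal A^+(r,t,i)$. Reversing all coordinates except the $i$th gives $\mathcal A^-(r,t,i)$. □

The next lemma shows what is gained from a random translation.

**Lemma 4.2.** *Let $1\le r\le n$ be an integer, and let $\tau$ be uniformly distributed on $\{r,\dots,2r-1\}^d$. For every regular path $\gamma$ and every $y\in\mathbb Z^d$,*

$$\mathbb E\sum_{k\ge1}V(\gamma_k-y\pm2\tau)\le C(\log n)D(r)r^{-s}.\tag{4.1}$$

**Proof.** There are at most $D(8r)\le CD(r)$ monomers with $|\gamma_k-y|\le8r$. Each of them contributes at most

$$r^{-d}\sum_{|x|\le12r}V(x)\le C(\log n)r^{-s}.$$

For $l\ge3$, there are at most $C2^{l\lambda/2}D(r)$ monomers with $2^lr<|\gamma_k-y|\le2^{l+1}r$. Since $|2\tau|<4r$, each of these contributes at most $C(2^lr)^{-\lambda}$. The sum over $l$ is at most $CD(r)r^{-\lambda}\le CD(r)r^{-s}$. □

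We now define the connectors. Put

$$r_0=\rho,\qquad r_{j+1}=\lceil r_j/K\rceil,$$

and let $J$ be the first index with $r_J=1$. Then $J\le\lceil1/\eta\rceil$ and $r_{J+1}=1$.

Let $\Gamma_{J+1}$ be the path of length zero. For $j=J,J-1,\dots,0$, construct the random path $\Gamma_j$ in three steps.

1. Choose $\tau=(\tau_1,\dots,\tau_d)$ uniformly from $\{r_j,\dots,2r_j-1\}^d$.
2. Given $\tau$, choose paths $\pi_{2i-1}\in\mathcal A^+(r_j,\tau_i,i)$ and $\pi_{2i}\in\mathcal A^-(r_j,\tau_i,i)$ for $1\le i\le d$, independently and with probabilities proportional to $w$. We call these paths *links of level $j$*.
3. Take $2d+1$ independent copies of $\Gamma_{j+1}$, independent of the choices above, and form the concatenation

$$\Gamma_j=\Gamma_{j+1}^{(0)}\,\pi_1\,\Gamma_{j+1}^{(1)}\,\pi_2\cdots\pi_{2d}\,\Gamma_{j+1}^{(2d)}.\tag{4.2}$$

The following properties are immediate from Lemma 4.1.

**(P1)** $\Gamma_0$ consists of $M=(2d+1)^{J+1}-1$ links, and $M$ is bounded independently of $n$. Its length is at most $Mn$, and its diameter is at most $C\rho$.

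**(P2)** For $j\le J$, the displacement of $\Gamma_j$ is $2\tau+\zeta$, where $\zeta$ is independent of $\tau$ and has non-negative coordinates. In particular, $\Gamma_0$ ends at height at least $2\rho$.

**(P3)** The probability of any given sequence of $M$ links in $\Gamma_0$ is at most $n^{CF}$ times the product of their weights.

**Lemma 4.3.** *Consider a concatenation of fixed regular paths and independent copies of $\Gamma_0$. Let $\pi$ be one of the links. Let $X$ be another link, or one of the fixed paths. Then the expected interaction of $\pi$ and $X$ is at most $CF$.*

**Proof.** Let $j$ be the level of $\pi$. If $X$ is a link, we may assume by symmetry that its level is at most $j$.

By (4.2), $\pi$ has a copy of $\Gamma_{j+1}$ on each side. These copies contain only links of level greater than $j$, so neither contains $X$. One of them therefore lies between $\pi$ and $X$ along the chain.

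Suppose $j<J$. Condition on everything outside this copy, and also on the vector $\zeta$ in (P2) for this copy. The shapes of $\pi$ and $X$ are then fixed. Their relative position is a fixed vector plus $\pm2\tau$, where $\tau$ is uniform on $\{r_{j+1},\dots,2r_{j+1}-1\}^d$. We apply Lemma 4.2 to $X$, once for each of the at most $m(r_j)$ monomers of $\pi$. The expected interaction is at most

$$C(\log n)\,m(r_j)D(r_{j+1})r_{j+1}^{-s}.$$

The same bound holds for $j=J$. In that case $r_{j+1}=1$, and (4.1) with $r=1$ is a deterministic estimate valid for every relative position.

Since $r_j/K\le r_{j+1}\le r_j$, the bound is at most $CK^s(\log n)m(r_j)D(r_j)r_j^{-s}$. By (3.8), this is at most $CF$. □

## 5. Gluing and the size of the polymer

The three theorems follow from the next proposition.

**Proposition 5.1.** *If $\kappa\in(\kappa_*,1]$ is admissible and $\eta$ satisfies (3.3), then $\kappa-\eta/2$ is admissible.*

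**Proof.** Fix $T$ as in (3.5). Let $\mathcal M$ be the set of regular paths of length $n$ whose heights satisfy

$$g_n\ge0\qquad\text{and}\qquad g_j-g_k\le\rho/2\quad\text{for all }0\le j<k\le n.\tag{5.1}$$

Write $W=w(\mathcal M)$.

*Step 1: reduction to $\mathcal M$.* Let $\gamma\in\mathcal G_T$. The $F$ differences $U_{p+2}(\gamma)-U_p(\gamma)$, $p=0,2,\dots,2F-2$, add up to at most $T$. One of them is therefore at most $T/F\le\rho$. For this $p$, the path $\gamma^{(p)}$ satisfies (5.1), by Lemma 3.1(b). It either belongs to $\mathcal M$ or is irregular. By (3.1) and Lemma 2.1(a),

$$w(\mathcal G_T)\le n^{CF}(W+1).\tag{5.2}$$

We shall show that $W\le n^{CF}$, and we may assume that $W>0$.

*Step 2: a long chain and its energy.* Let $X_1,\dots,X_N$ be independent elements of $\mathcal M$, chosen with probabilities $w/W$. Let $\Gamma^1,\dots,\Gamma^N$ be independent copies of $\Gamma_0$, independent of the $X_i$. Consider the concatenation

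$$X_1\Gamma^1X_2\Gamma^2\cdots X_N\Gamma^N.$$

Regard it as made of $N(M+1)$ pieces, namely the paths $X_i$ and the links. Let $I$ be the total interaction between these pieces. We claim that

$$\mathbb EI\le CNF.\tag{5.3}$$

Let $a_i$ and $b_i$ be the heights at which $X_i$ starts and ends in the long chain. By (5.1) and (P2), we have $a_i\le b_i$ and $a_{i+1}\ge b_i+2\rho$. Hence

$$a_j-b_i\ge2\rho(j-i),\qquad i<j.\tag{5.4}$$

By (5.1), all monomers of $X_i$ have heights in $[a_i-\rho/2,\,b_i+\rho/2]$. For $i<j$, the paths $X_i$ and $X_j$ are therefore at distance at least $\rho(j-i)$.

Call $X_i\Gamma^i$ the $i$th *period*. By (P1), it has at most $Cn$ monomers, with heights in $[a_i-C\rho,\,b_i+C\rho]$. By (5.4), there is a constant $i_0$ such that the $i$th and $j$th periods are at distance at least $\rho(j-i)$ whenever $j-i\ge i_0$.

Consider all pairs $(X_i,X_j)$, together with all pairs of pieces that are at least $i_0$ periods apart. Since $\lambda>1$, they contribute to $I$ at most

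$$CN\sum_{l=1}^\infty\frac{n^2}{(l\rho)^\lambda}\le CNn^2R^{-\lambda}\le CNn^{\kappa-\lambda\eta}\le CNF.$$

There remain at most $CN$ pairs of pieces, and each of them contains a link. By Lemma 4.3, applied conditionally on the $X_i$, each has expected interaction at most $CF$. This proves (5.3).

*Step 3: the weight of the long chains.* By (P3), the probability of any given sequence of pieces is at most $W^{-N}n^{CFN}$ times the product of their weights. The concatenation has length at most $N(M+1)n$. A given path arises from at most $(n+1)^{MN}$ sequences, because the sequence is determined by the path and the lengths of the links.

The lower bound in (2.2), Jensen's inequality and (5.3) now give

$$\begin{aligned}(n+1)^{MN}\sum_{m\le N(M+1)n}z_m&\ge W^Nn^{-CFN}\,\mathbb Ee^{-c_2I}\\&\ge W^Nn^{-CFN}\exp\{-c_2CNF\}.\end{aligned}$$

Keep $n$ fixed, take $N$th roots, and let $N\to\infty$. By (2.1), the $N$th root of the sum on the left tends to $1$. We obtain $W\le n^{CF}$.

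By (5.2), every class $\mathcal G_T$ of weight at least one has weight at most $n^{CF}$. There are $n+1$ classes, so for all large $n$,

$$\log z_n\le CF\log n\le n^{\kappa-\eta/2}.$$

The finitely many remaining values of $n$ are absorbed into the constant in (2.3). □

**Proof of Theorem 1.2.** Let $\kappa_0\le1$ be the infimum of the admissible exponents. Every $\kappa\in(\kappa_0,1]$ is admissible, and so is $1$.

Suppose that $\kappa_0>\kappa_*$, and choose $\eta$ satisfying (3.3) at $\kappa_0$. These inequalities are strict and continuous in $\kappa$, so the same $\eta$ works for all $\kappa$ close to $\kappa_0$. Choose such a $\kappa$ that is admissible and smaller than $\kappa_0+\eta/2$. By Proposition 5.1, the exponent $\kappa-\eta/2<\kappa_0$ is admissible, a contradiction.

Thus every exponent in $(\kappa_*,1]$ is admissible. Given $\kappa>\kappa_*$, applying (2.3) with a slightly smaller exponent yields (1.7).

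If $2\le\lambda\le d$, then $\nu_*=2/\lambda$ and $\kappa_*=0$. If $d=3<\lambda$, then $\kappa_*=\nu_*(2-3\nu_*)$, which is less than $1/4$ because $\nu_*>1/2$. □

**Proof of Theorem 1.3.** We have just shown that $\kappa$ is admissible. Since $z_n\ge1$, the $\mathbf P_n$-probability of a set of paths is at most its weight. The claim is therefore Lemma 2.1(a). □

**Proof of Theorem 1.1.** The formulas (1.4) and (1.5) come from solving the quadratic equation, and $\nu_*>1/2$ by Lemma 3.2.

Given $\nu<\nu_*$, choose $\nu'\in(\nu,\nu_*)$ with $\nu'\ge1/\lambda$. Then $\kappa=2-\lambda\nu'$ lies in $(\kappa_*,1]$. Apply Theorem 1.3 with this $\kappa$ and with

$$r=(2A)^{-2/\lambda}n^{\nu'}.$$

The right-hand side of (1.8) then equals $n/2$. With probability at least $1-\exp\{-n^\kappa\}$, every monomer is thus at distance greater than $r$ from at least $n/2$ others. On this event $G_n\ge r/2$, which exceeds $n^\nu$ for large $n$. This proves (1.3). □
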